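\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{letteredtheorem}{Theorem}
\renewcommand{\theletteredtheorem}{\Alph{letteredtheorem}}
\newtheorem{letteredcorollary}[letteredtheorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\dimG}{\dim_\Gamma}
\DeclareMathOperator{\vol}{vol}

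\title{The Severi inequality for threefolds via almost injective twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth complex projective threefold \(M\) with generically large fundamental group satisfies
\[
        \vol(K_M)\geq 12\,\chi(M,K_M).
\]
The constant is optimal. The inequality was known for threefolds of maximal Albanese dimension. We also prove a three-dimensional form of Reid's conjecture on surfaces below the Severi line: apart from those of bounded volume, minimal threefolds of general type with \(K^3<(12-\varepsilon)p_g\) are covered by curves or surfaces of bounded canonical degree.

The proof twists \(L^2\)-sections on a covering by a pair of Clifford modules, and uses recentering to reduce to a Koszul complex of polynomials. In every dimension, the same recentering gives the sharp bound \(\vol(B)\geq n!\,h^0_{(2)}(B)\) for line bundles on generically large coverings.
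\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Severi inequality states that a minimal surface of maximal Albanese dimension satisfies \(K^2\geq4\chi\). It was proved by Pardini \cite{Pardini}. Barja \cite{Barja} and Zhang \cite{Zhang14} extended it to the inequality
\begin{equation}\label{eq:severi}
        \vol(K_M)\geq 2\,n!\,\chi(M,K_M)
\end{equation}
for \(n\)-folds of maximal Albanese dimension; see \cite{BPS} for refinements. These proofs pull back the multiplication maps of the Albanese variety. This produces \'etale covers carrying divisors whose degree is negligible compared with the degree of the cover.

Reid proposed that the line \(K^2=4\chi\) has a meaning which does not involve one-forms. He conjectured that a minimal surface of general type below this line has a fundamental group which is finite or commensurable with that of a curve \cite{Reid79}. He also conjectured that surfaces with \(K^2\leq(4-\varepsilon)\chi\) and \(\chi\) large carry pencils of bounded genus \cite{Reid90}. See \cite{MP} for the history, and \cite[Section~11]{Zhang17} for a question of the same type about irregular varieties of higher dimension.

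We answer the two corresponding questions in dimension three. Does \eqref{eq:severi} hold whenever the fundamental group is large? And must a threefold well below the line \eqref{eq:severi} be covered by subvarieties of bounded degree? Largeness is understood in the sense of Koll\'ar \cite{Kollar}.

\begin{definition}
Let \(M\) be a smooth connected complex projective variety. A connected Galois covering \(X\to M\) is generically large if a very general point of \(X\) lies on no compact irreducible analytic subset of positive dimension. The fundamental group of \(M\) is generically large if the universal covering has this property.
\end{definition}

For a line bundle \(B\) on \(M\), let \(h^0_{(2)}(X,B)\) be the von Neumann dimension of the space of \(L^2\)-holomorphic sections of its lift. Recall that \(\vol(B)=\limsup_k n!\,h^0(M,kB)/k^n\).

\begin{letteredtheorem}\label{thm:A}
Let \(M\) be a smooth complex projective threefold with generically large fundamental group. Then
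\[
        \vol(K_M)\geq12\,\chi(M,K_M).
\]
Moreover, \(\vol(K_M)\geq12\,h^0_{(2)}(X,K_M)\) for every generically large covering \(X\to M\).
\end{letteredtheorem}

Applied to the trivial covering, our argument gives a statement in which the fundamental group plays no role.

\begin{letteredtheorem}\label{thm:B}
For every \(\varepsilon>0\) there is a constant \(C(\varepsilon)\) with the following property. Let \(M_0\) be a minimal projective threefold of general type with terminal singularities. Suppose that
\[
        K_{M_0}^{\dim Y}\cdot Y\geq C(\varepsilon)
\]
for every positive-dimensional subvariety \(Y\subseteq M_0\) through a very general point. Then
\[
        K_{M_0}^3\geq(12-\varepsilon)\,p_g(M_0).
\]
\end{letteredtheorem}

Without the hypothesis on subvarieties, the optimal slope is \(4/3\), by the Noether inequality of Chen--Chen--Jiang \cite{CCJ}. Our third result holds in every dimension. It is the counterpart, for large coverings, of Barja's Clifford--Severi inequality for arbitrary line bundles \cite{Barja}.

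\begin{letteredtheorem}\label{thm:C}
Let \(X\to M\) be a generically large covering of a smooth projective variety of dimension \(n\geq2\). Then every line bundle \(B\) on \(M\) satisfies
\[
        \vol(B)\geq n!\,h^0_{(2)}(X,B).
\]
\end{letteredtheorem}

A K\"ahler form with exact lift forces largeness, so Theorem~\ref{thm:A} yields an inequality between Chern numbers.

\begin{letteredcorollary}\label{cor:D}
Let \(M\) be a smooth projective threefold with a K\"ahler form whose lift to the universal cover is exact, for instance an aspherical one. Then
\[
        K_M\cdot c_2(M)\leq2K_M^3.
\]
\end{letteredcorollary}

\begin{example}
The constants are optimal. A double cover of an abelian threefold branched along a smooth divisor in \(|2A|\), with \(A\) ample, has \(K^3=2A^3\) and \(\chi(K)=A^3/6\). It gives equality in Theorem~\ref{thm:A} and Corollary~\ref{cor:D}. A double cover of \(\mathbb P^3\) branched in degree \(2m+8\) has \(K^3=2m^3\) and \(p_g=\binom{m+3}{3}\), so \(\varepsilon\) cannot be removed from Theorem~\ref{thm:B}. Ample line bundles on abelian varieties give equality in Theorem~\ref{thm:C}.
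\end{example}

\begin{example}
Let \(M\) be a three-dimensional smooth complete intersection of ample divisors in a smooth compact quotient of an irreducible bounded symmetric domain of rank at least two. Its fundamental group has property (T), so no finite \'etale cover of \(M\) has a nonzero holomorphic one-form. Theorem~\ref{thm:A} applies to \(M\) and to every threefold dominating it. In general, we assume neither linearity nor residual finiteness of the fundamental group.
\end{example}

\begin{remark}
We do not prove \eqref{eq:severi} for large fundamental groups in dimensions \(n\geq4\). The analytic arguments work in every dimension, but the algebraic input, Theorem~\ref{thm:twists}(ii), is established only for \(n=3\). The complementary lower bound \(\chi(M,K_M)\geq0\) was conjectured by Koll\'ar; see \cite{DW} for the linear case.
\end{remark}

Our use of a twist on the cover was suggested by the work of Bei and Cecchini \cite{BC} on scalar curvature. Following Gromov \cite{Gromov91}, they twist spinors by a bundle which exists only on the universal cover and depends on a real parameter, while von Neumann dimensions remain tied to characteristic numbers of the base. They then let the twist degenerate, recenter by deck transformations, and renormalize, so that a global estimate becomes an exact local equation. Our recentering loosely resembles this second step, although we do not use the theorems of \cite{BC}.

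Our twist is built from random holomorphic sections on the cover, acting by Clifford contraction on two exterior algebras. The real parameters are the relative degrees in these algebras. We choose them to be
\begin{equation}\label{eq:theta}
        \theta_\pm=\frac{3\pm\sqrt3}{6},
        \qquad\text{the roots of }1-6\theta+6\theta^2 .
\end{equation}
The twist then has relative rank close to \(\theta_-\theta_+=1/6\). By the residue theorem, twisted canonical forms span an isotropic subspace along a random complete intersection. This supplies the remaining factor \(2\) in the constant \(12\). The main task is to show that almost no twisted form vanishes on the complete intersection. Recentering reduces this to a statement about polynomials, which we prove by a degeneration to lines and points in the plane.

Several ingredients have well-known origins. Koszul complexes of linear systems go back to Green \cite{Green}, and their use for lower bounds on the rank of a tensor to Landsberg--Ottaviani \cite{LO}. Comparing Betti numbers with a binomial distribution is in the spirit of \cite{EEL}. We also use Gaussian sections \cite{EK,SZ} and Okounkov's valuations \cite{Okounkov}. The use of noncompactness to create positivity on large coverings appears in \cite{Kollar,Takayama}.

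Section~\ref{sec:prelim} fixes the analytic framework, and Section~\ref{sec:twists} constructs the twists. Section~\ref{sec:volume} bounds the volume from below in terms of a twisted kernel. In Section~\ref{sec:recentering} we show that this kernel is small and deduce the results above.

\section{Analytic preliminaries}\label{sec:prelim}

Throughout, \(M\) is a smooth projective variety of dimension \(n\geq2\), and \(X\to M\) is a connected Galois covering whose group \(\Gamma\) is trivial or infinite. Metrics and line bundles are lifted from \(M\) without change of notation. We fix a relatively compact measurable fundamental domain \(\mathcal F\subset X\).

\subsection{Invariant random subspaces}

Let \((\Omega,\Prob)\) be a point if \(\Gamma\) is trivial, and the Bernoulli shift \([0,1]^\Gamma\) otherwise. The action of \(\Gamma\) is ergodic and essentially free. Let \(\mathcal H=\ell^2(\Gamma)\otimes\mathcal H_0\), with \(\mathcal H_0\) separable. An \emph{invariant random subspace} of \(\mathcal H\) is a measurable family of closed subspaces with \(W_{\gamma\omega}=\gamma W_\omega\). Its dimension is
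\[
        \dimG W=\E\sum_i\|P_{W_\omega}(\delta_e\otimes f_i)\|^2,
\]
where \((f_i)\) is an orthonormal basis of \(\mathcal H_0\) and \(P_W\) is the orthogonal projection. We use the same definition after multiplying \(\Omega\) by another probability space with a measure-preserving action.

This is the dimension attached to the trace of the crossed product; see \cite{Gaboriau}. It is faithful and additive, and it is continuous along decreasing sequences of finite dimension. For an equivariant family \(J\) of bounded operators, polar decomposition gives
\begin{equation}\label{eq:rank}
        \dimG W=\dimG(W\cap\ker J)+\dimG\overline{JW}.
\end{equation}

\begin{lemma}\label{lem:usc}
Let \(W^j\) and \(W\) be invariant random subspaces of a fixed one of finite dimension. Suppose that, almost surely, every weak subsequential limit of a bounded sequence \(F_j\in W^j\) lies in \(W\). Then \(\limsup_j\dimG W^j\leq\dimG W\).
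\end{lemma}

\begin{proof}
Fix \(f\in\mathcal H\) and put \(F_j=P_{W^j}f\). Pass to a subsequence along which \(\|F_j\|\) tends to its upper limit \(\ell\) and \(F_j\rightharpoonup F\in W\). Then
\[
        \ell^2=\lim\langle F_j,f\rangle=\langle F,P_Wf\rangle\leq\ell\,\|P_Wf\|.
\]
Thus \(\ell\leq\|P_Wf\|\), and the reverse Fatou lemma gives the claim.
\end{proof}

\subsection{Base points}

The space \(H^0_{(2)}(X,B)\) of \(L^2\)-holomorphic sections has finite dimension \(h^0_{(2)}(X,B)\), equal to the integral over \(\mathcal F\) of its Bergman function. We call \(B\) \emph{free on \(X\)} if these sections have no common zero.

\begin{lemma}\label{lem:free}
If \(h^0_{(2)}(X,B)>0\), there are a composition of smooth blow-ups \(\mu:M'\to M\) and an effective divisor \(D\) such that \(L=\mu^*B-D\) is free on \(X'=X\times_MM'\), and
\[
        h^0_{(2)}(X',L)=h^0_{(2)}(X,B),\qquad L^n\leq\vol(B).
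\]
If \(X\) is generically large, so is \(X'\).
\end{lemma}

\begin{proof}
The base ideal of \(H^0_{(2)}(X,B)\) is coherent and invariant, so it descends to \(M\). Choose \(\mu\) so that its pullback is \(\mathcal O(-D)\). Pullback followed by division by the equation of \(D\) identifies the two spaces of sections. The two norms are equivalent, by local Cauchy estimates and cocompactness. The Bergman metric on \(L\) is invariant and semipositive, so \(L\) is nef and \(L^n=\vol(L)\leq\vol(B)\). The last assertion holds because \(X'\to X\) is a proper modification.
\end{proof}

\subsection{Gaussian sections}\label{subsec:gauss}

Let \(L\) be a Hermitian line bundle and \(V=H^0_{(2)}(X,L)\), with orthonormal basis \((e_i)\). Let \(U\subseteq V\) be an invariant random subspace. An \emph{admissible operator} for \(U\) is a uniformly bounded, measurable, equivariant family \(Q_\omega:V\to U_\omega\). Its Gaussian section is
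\[
        \sum_i\xi_i\,Q_\omega e_i,
\]
where the \(\xi_i\) are independent standard complex Gaussian variables, independent of \(\omega\). The series converges locally uniformly almost surely. It is equivariant for the Gaussian action associated with the representation \(V\).

We always use the same variables \(\xi_i\) for different operators. If the pointwise variances of a sequence of Gaussian holomorphic functions tend to zero locally uniformly, then a subsequence tends to zero locally uniformly almost surely, by Cauchy's estimates. In particular, norm convergence of admissible operators gives such convergence of their sections.

\begin{lemma}\label{lem:zeros}
Suppose that \(L\) is free on \(X\) and that \(Q\geq c>0\) on \(V\). Let \(s=(s_1,\dots,s_n)\) be independent copies of the Gaussian section, and let \(Z\) be their common zero set. Almost surely all zeros are transverse, and they avoid any given null set. Moreover,
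\begin{equation}\label{eq:density}
        \E\,\#(Z\cap\mathcal F)=L^n,
\end{equation}
and there is a constant \(C\) such that, for every measurable \(g:X\to[0,\infty)\),
\begin{equation}\label{eq:KR}
        \E\sum_{z\in Z}g(z)\bigl(1+|\det\nabla s(z)|^{-1}\bigr)\leq C\int_Xg .
\end{equation}
\end{lemma}

\begin{proof}
Condition on \(\omega\). The function \(u_\omega=\log\sum_i|Q_\omega e_i|^2\) and its derivatives are bounded, uniformly in \(\omega\). Thus \(s(x)\) has a uniformly bounded density \(p_x\), and \(\nabla s(x)\) has uniformly bounded variance. Transversality follows from \cite[Proposition~6.5]{AW}. The Kac--Rice formula \cite[Chapter~6]{AW} states that, for a nonnegative function \(G\) of the point and the one-jet of \(s\),
\[
        \E\sum_{z\in Z}G=\int_X\E\bigl[G\,|\det\nabla s|^2\bigm|s(x)=0\bigr]\,p_x(0).
\]
This gives \eqref{eq:KR}, and hence the assertion about null sets. For \(G=1\), the integrand is \((c_1(L,h)+\frac{i}{2\pi}\partial\bar\partial u_\omega)^n\); see \cite{EK,SZ}. It differs from \(c_1(L,h)^n\) by the differential of a bounded equivariant form. The expectation of that form descends to \(M\), and Stokes' theorem gives \eqref{eq:density}.
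\end{proof}

\section{Almost injective twists}\label{sec:twists}

\subsection{The almost injective condition}

Let \(P_T\) be the space of polynomials of degree at most \(T\) in \(n\) variables, and put \(N_T=\dim P_T\). A general \(s\in P_T^n\) has a zero set \(Z(s)\subset\C^n\) consisting of \(T^n\) transverse points.

\begin{definition}
A twist of width \(b\) and rank \(\rho\) is a matrix \(\Phi(y)\) with \(b\) columns, whose entries are homogeneous polynomials of one degree in \(y\in\C^r\), and whose maximal rank is \(\rho\). For \(T\geq1\), it is \((T,\varepsilon)\)-injective if, for general \(s\in P_T^n\) and \(a\in P_T^r\),
\[
        \dim\{F\in P_T^b:\Phi(a(z))F(z)=0\text{ for all }z\in Z(s)\}\leq\varepsilon\,bN_T .
\]
\end{definition}

The rank is bounded on all of \(\C^r\), whereas injectivity is tested only on polynomials. This is what allows a twist to be used on an arbitrary variety.

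\begin{theorem}\label{thm:twists}
Let \(\varepsilon>0\). For all sufficiently large \(T\), there is a \((T,\varepsilon)\)-injective twist
\begin{enumerate}[label=\textup{(\roman*)}]
\item with \(\rho/b=1/n!\), for any given \(n\geq2\);
\item which is a symmetric matrix of quadratic forms with \(\rho/b\leq\frac16+\varepsilon\), if \(n=3\).
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of \textup{(i)}]
Take \(s\) general, and let \(a\) be a basis of \(P_T\). By the general position theorem \cite[Chapter~III, \S1]{ACGH}, any \(N_T-n\) points of \(Z(s)\) impose independent conditions on \(P_T\). Divide \(Z(s)\) into \(b=n!\) sets \(Z_i\), each with at least \(\lfloor T^n/n!\rfloor\) points. The vectors \(a(z)\) are pairwise nonproportional. Hence there are forms \(\varphi_i\) of a common degree such that, on \(Z(s)\), the function \(\varphi_i(a(z))\) is nonzero exactly on \(Z_i\).

For the row \(\Phi=(\varphi_1,\dots,\varphi_b)\), the kernel has dimension at most \(b(N_T-\lfloor T^n/n!\rfloor)=o(N_T)\). By semicontinuity, this bound holds for general \((s,a)\).
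\end{proof}

The rest of this section proves (ii).

\subsection{Koszul kernels at the critical parameters}

Let \(a_1,\dots,a_r\) be a basis of a space \(A\) of polynomials, and let \(\psi_i\) be contraction with the \(i\)-th dual basis vector on \(\Lambda A\). The Koszul operator
\[
        \Psi=\sum_ia_i\psi_i
\]
acts on polynomials with values in \(\Lambda A\). It is independent of the basis, and \(\Psi^2=0\).

For a finite-dimensional space \(W\), a graded subquotient \(G=\bigoplus_p G_p\) of \(W\otimes\Lambda A\), and \(0<\theta<1\), put
\[
        |G|_\theta=\sum_p\theta^p(1-\theta)^{r-p}\dim G_p .
\]
Then \(|W\otimes\Lambda A|_\theta=\dim W\). An injective map of degree \(-1\) divides \(|\cdot|_\theta\) by \(u=\theta/(1-\theta)\). For the parameters \eqref{eq:theta}, the values of \(u\) are
\begin{equation}\label{eq:u}
        u_\pm=2\pm\sqrt3,\qquad u_-u_+=1,\qquad u_-+u_+=4.
\end{equation}

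We shall repeatedly degenerate equations as follows. Multiplying the \(\psi_i\) by nonzero constants amounts to conjugating by a graded automorphism of \(\Lambda A\), so it preserves the graded dimensions of solution spaces. In a limit of linear systems, these dimensions can only increase.

\begin{lemma}\label{lem:box}
Let \(A\) and \(W\) be the spaces of polynomials in \(x,y\) of degree at most \(k\), respectively less than \(k\), in each variable. Let \(\Psi',\Psi''\) be the Koszul operators of the two summands of \(A\oplus A\). For \(\theta=\theta_\pm\), as \(k\to\infty\),
\[
        \bigl|\{F\in W\otimes\Lambda(A\oplus A):\Psi'F=\Psi''F=0\}\bigr|_\theta=o(k^2).
\]
\end{lemma}

\begin{proof}
Choose distinct numbers \(y_1,\dots,y_k\). Set \(p_0=\prod_w(y-y_w)\), and \(p_w=p_0/(y-y_w)\) for \(1\leq w\leq k\). For each \(0\leq w\leq k\), choose distinct numbers \(x_{w1},\dots,x_{wk}\), and define \(q_{w0}(x),\dots,q_{wk}(x)\) from them in the same way. The products \(p_wq_{wv}\) form a basis of \(A\), in which
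\[
        \Psi'=\sum_wp_w(y)\phi_w(x),\qquad \phi_w(x)=\sum_vq_{wv}(x)\psi_{wv}.
\]
The equation \(\Psi'F=0\) is equivalent to
\[
        \phi_wF(x,y_w)=0\quad(w\geq1),\qquad
        \phi_0F+\sum_{w\geq1}\phi_w\frac{F-F(x,y_w)}{y-y_w}=0 .
\]
Multiply the \(\psi_{wv}\) with \(w\geq1\) by \(t\), and let \(t\to0\). The first equations are unchanged after division by \(t\), and the last becomes \(\phi_0F=0\).

These \(k+1\) equations involve disjoint sets of contractions. We may therefore repeat the degeneration in the variable \(x\) in each of them. The resulting system is \(\psi_{wv}F|_{Z_{wv}}=0\) for all \(w,v\), where, for \(w,v\geq1\),
\[
        Z_{00}=\C^2,\quad Z_{0v}=\{x=x_{0v}\},\quad Z_{w0}=\{y=y_w\},\quad Z_{wv}=\{(x_{wv},y_w)\}.
\]
Treat \(\Psi''\) in the same way, with its own nodes, and take all the nodes general.

Write \(F=\sum_IF_Ie_I\) in the exterior basis. The limiting system says that \(F_I\) vanishes on \(Z_i\) for every \(i\in I\). The quantity in the lemma is thus at most the expected dimension of
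\[
        W_I=\{f\in W:f|_{Z_i}=0\text{ for all }i\in I\},
\]
where each index belongs to \(I\) independently with probability \(\theta\).

Suppose that \(I\) selects \(k-\alpha\) of the \(2k\) vertical lines and \(k-\beta\) of the \(2k\) horizontal lines. Let \(\ell=k+\beta\) be the number of remaining horizontal lines, and let \(c\) be the least number of selected points on one of them. By Hoeffding's inequality, with probability tending to one,
\[
        \alpha,\beta=(1-2\theta)k+O(k^{2/3}),\quad
        \ell=2(1-\theta)k+O(k^{2/3}),\quad
        c=\theta k+O(k^{2/3}).
\]
For \(\theta=\theta_+\), this gives \(\alpha<0\) and \(W_I=0\).

For \(\theta=\theta_-<1/3\), it gives \(0<c<\alpha\) and \(\beta>0\). After division by the selected lines, an element of \(W_I\) has degrees less than \(\alpha\) in \(x\) and less than \(\beta\) in \(y\). It vanishes at \(c\) general points on each of \(\ell\) horizontal lines. Specialize the abscissas of these points, cyclically, to \(\alpha\) distinct values. Each of the corresponding vertical lines then contains at least \(\lfloor\ell c/\alpha\rfloor\) distinct points. The polynomial is determined by its restrictions to these lines, so
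\[
        \dim W_I\leq\alpha\bigl(\beta-\lfloor\ell c/\alpha\rfloor\bigr)_+
        \leq(\alpha\beta+\alpha-\ell c)_+ .
\]
This is \(o(k^2)\), because \((1-2\theta)^2-2\theta(1-\theta)=1-6\theta+6\theta^2=0\). Since \(\dim W_I\leq k^2\) always, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:strand}
Let \(n=3\), and let \(\Psi\) be the Koszul operator of \(P_T\). For \(\theta=\theta_\pm\), its kernel on \(P_T\otimes\Lambda P_T\) satisfies \(|\ker\Psi|_\theta=o(N_T)\) as \(T\to\infty\).
\end{proposition}

\begin{proof}
We first choose weights in one variable, for a block length \(m\geq1\). Let \(f:\Z\to\mathbb R\) have slope \(c\) on \([cm,(c+1)m]\), for every \(c\in\Z\). Let \(g\) have slope \(c\) on \([cm,(c+1)m-1]\), and slope \(c+\frac12\) on the following unit interval. Put
\[
        e_m(i,j)=f(i)+g(j)-\min_{i'+j'=i+j}\bigl(f(i')+g(j')\bigr)\geq0 .
\]
The functions \(f(i)-ci\) and \(g(j)-cj\) are minimal exactly when
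\begin{equation}\label{eq:block}
        cm\leq i\leq(c+1)m,\qquad cm\leq j<(c+1)m .
\end{equation}
The corresponding sums \(i+j\) fill the intervals \([2cm,2(c+1)m)\), which partition \(\Z\). Hence \(e_m(i,j)=0\) if and only if \eqref{eq:block} holds for some \(c\).

Fix \(k\), and let \(e(\alpha,\beta)=e_k(\alpha_1,\beta_1)+e_k(\alpha_2,\beta_2)+e_1(\alpha_3,\beta_3)\). In the monomial basis, \(\Psi F=0\) is the system \(\sum_{\alpha+\beta=\gamma}\psi_\alpha F_\beta=0\). Rescaling the contractions, the unknowns and the equations turns it into
\[
        \sum_{\alpha+\beta=\gamma}t^{e(\alpha,\beta)}\psi_\alpha F_\beta=0 .
\]
As \(t\to0\), this splits into independent systems, one for each box of size \(k\times k\times1\). The unknowns are indexed by the half-open box and the contractions by the closed box.

If the closed box lies in the simplex of exponents of \(P_T\), its system is \((\Psi'+z_3\Psi'')F=0\), up to a monomial factor, with \(F\) independent of \(z_3\). This is the system of Lemma~\ref{lem:box}; the unused exterior variables contribute a factor one to \(|\cdot|_\theta\). There are at most \(N_T/k^2\) such boxes. The other boxes contain \(O_k(T^2)\) exponents. Let \(T\to\infty\), and then \(k\to\infty\).
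\end{proof}

\subsection{The quadratic twist}

Identify \(P_T\) with the forms of degree \(T\) in \(S=\C[z_0,\dots,z_3]\), and write \(N=N_T\) and \(r=N-4\). Let \(s_0,\dots,s_3,a_1,\dots,a_r\) be a general basis of \(S_T\). The ring \(R=S/(s_0,\dots,s_3)\) is Gorenstein, with socle in degree \(4T-4\). Put
\[
        A_j=R_{jT},\qquad A'_j=R_{jT-4}.
\]
Multiplication identifies \(A_j^*\) with \(A'_{4-j}\). The Hilbert series \((1-t^T)^4/(1-t)^4\) gives
\begin{equation}\label{eq:141}
        \dim A_1=N+o(N),\quad \dim A_2=4N+o(N),\quad \dim A_3=N+o(N).
\end{equation}
Let \(\Lambda=\Lambda\C^r\), and let \(\Psi=\sum_{i=1}^ra_i\psi_i\) act on \(R\otimes\Lambda\).

\begin{lemma}\label{lem:exact}
For \(\theta=\theta_\pm\), all homology spaces of
\[
        0\longrightarrow A_1\otimes\Lambda\xrightarrow{\ \Psi\ }A_2\otimes\Lambda
        \xrightarrow{\ \Psi\ }A_3\otimes\Lambda\longrightarrow0
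\]
have \(|\cdot|_\theta=o(N)\).
\end{lemma}

\begin{proof}
The sequence \(s_0,\dots,s_3\) is regular on the modules \(\bigoplus_jS_{jT}\) and \(\bigoplus_jS_{jT-4}\). Their Koszul homology with respect to \((s,a)\) therefore equals, with both gradings, that of \(\bigoplus A_j\) and \(\bigoplus A_j'\) with respect to \(a\). We have \(A_0=\C\), \(A'_0=0\) and \(P_{T-4}\subset P_T\). Passing from \(N\) to \(r\) exterior variables changes the weights by the constant factor \((1-\theta)^{-4}\). Proposition~\ref{prop:strand} thus shows that the kernels of \(\Psi\) on \(A_1\otimes\Lambda\) and on \(A'_1\otimes\Lambda\) have size \(o(N)\), for both parameters.

The cokernel in \(A_3\otimes\Lambda^p\) is dual to the kernel in \(A'_1\otimes\Lambda^{r-p}\). As \(\theta_-+\theta_+=1\), the cokernel also has size \(o(N)\). By \eqref{eq:141}, the cycles in the middle term have size \((4-u)N+o(N)\), and the boundaries have size \(N/u+o(N)\). These agree up to \(o(N)\), by \eqref{eq:u}.
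\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twists}\textup{(ii)}]
Let \(\Psi_-\) and \(\Psi_+\) be the two commuting copies of \(\Psi\) on \(R\otimes\Lambda\otimes\Lambda\). Measure bigraded spaces by \(|\cdot|\), using the weights of \(\theta_-\) in the first factor and those of \(\theta_+\) in the second. Let \(\cN\) be the kernel of \(\Psi_-\Psi_+\) on \(A_1\otimes\Lambda\otimes\Lambda\).

By Lemma~\ref{lem:exact}, \(|\Psi_-\cN|=|\cN|/u_-+o(N)\). The space \(\Psi_-\cN\) consists of \(\Psi_+\)-cycles. By the same lemma, the \(\Psi_+\)-boundaries in it form a subspace of codimension \(o(N)\). If \(\Psi_-F=\Psi_+F'\), then \(\Psi_-\Psi_+F'=0\), so these boundaries lie in \(\Psi_+\cN\). Hence
\[
        |\cN|/u_-\leq|\cN|/u_++o(N).
\]
Since \(u_-<u_+\), it follows that \(|\cN|=o(N)\).

Put \(\eta(p,q)=\dim\cN_{p,q}\big/\bigl(N\binom rp\binom rq\bigr)\in[0,1]\). We have shown that its mean tends to zero when \(p,q\) are independent binomial variables with parameters \((r,\theta_-)\) and \((r,\theta_+)\). The law of \((r+1-q,r+1-p)\) is the translate by \((1,1)\) of the law of \((p,q)\). The total variation distance between these laws tends to zero. We can therefore choose \(p,q\), depending on \(T\), with
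\[
        p/r\to\theta_-,\quad q/r\to\theta_+,\quad
        \eta(p,q)\to0,\quad \eta(r+1-q,r+1-p)\to0 .
\]
With \(\iota_y=\sum y_i\psi_i\), define
\[
        \Phi_0(y)=\iota_y\otimes\iota_y:\Lambda^p\otimes\Lambda^q\to\Lambda^{p-1}\otimes\Lambda^{q-1},
        \qquad
        \Phi=\begin{pmatrix}0&\Phi_0^t\\ \Phi_0&0\end{pmatrix}.
\]
This is a symmetric matrix of quadratic forms, and
\[
        \frac\rho b=
        \frac{2\binom{r-1}{p-1}\binom{r-1}{q-1}}{\binom rp\binom rq+\binom r{p-1}\binom r{q-1}}
        \longrightarrow\theta_-\theta_+=\frac16 .
\]

The homogeneous ideal of \(Z(s_1,s_2,s_3)\) is \((s_1,s_2,s_3)\). So if \(\Phi_0(a)F\) vanishes on this set, the image of \(F\) in \(A_1\otimes\Lambda^p\otimes\Lambda^q\) lies in \(\cN_{p,q}\). Such \(F\) form a space of dimension at most \((\eta(p,q)N+4)\binom rp\binom rq\). Under the isomorphisms \((\Lambda^j)^*\cong\Lambda^{r-j}\) and the exchange of the two factors, \(\Phi_0^t\) is, up to sign, the same map for the pair \((r+1-q,r+1-p)\). The kernel for \(\Phi\) thus has dimension \(o(bN)\).
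\end{proof}

\section{The volume lower bound}\label{sec:volume}

Fix a twist \(\Phi\), a line bundle \(L\), and \(V=H^0_{(2)}(X,L)\). Let \(Q\) be admissible for an invariant random subspace \(U\subseteq V\). Take \(n+r\) independent copies \(s_1,\dots,s_n,a_1,\dots,a_r\) of its Gaussian section. Let \(Z\) be the set of transverse common zeros of \(s_1,\dots,s_n\). Define the twisted kernel and the defect of \(U\) by
\[
        \cK(U,Q)=\{F\in U^b:\Phi(a(z))F(z)=0\text{ for all }z\in Z\},
        \qquad
        \kappa(U)=\inf_Q\dimG\cK(U,Q).
\]
Since \(\Phi\) is homogeneous, the condition does not depend on a trivialization of \(L\).

\begin{theorem}\label{thm:volume}
Suppose that \(L\) is free on \(X\). Then
\begin{equation}\label{eq:one}
        b\dimG V-\kappa(V)\leq\rho\,L^n .
\end{equation}
If, in addition, \(\Phi\) is symmetric of degree \(n-1\) and \(K_M-L\) has a nonzero section \(\zeta\), then
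\begin{equation}\label{eq:two}
        b\dimG V-\kappa(V)\leq\tfrac12\rho\,L^n .
\end{equation}
\end{theorem}

In the definition of \(\kappa(V)\) we may restrict to operators with \(Q\geq c>0\). Indeed, replacing \(Q\) by \((QQ^*)^{1/2}\) does not change the law of the sections. Transverse zeros persist under locally uniform convergence, and weak convergence in \(V\) implies locally uniform convergence. Hence Lemma~\ref{lem:usc} applies to a subsequence of the spaces \(\cK(V,Q+1/j)\), with limit space \(\cK(V,Q)\). For the rest of this section we assume \(Q\geq c>0\).

\subsection{The residue identity}

Under the hypotheses of \eqref{eq:two}, each \(z\in Z\) carries a symmetric bilinear form
\[
        q_z(v,v')=\frac{\zeta(z)\,v^t\,\Phi(a(z))\,v'}{ds_1\wedge\dots\wedge ds_n(z)},
        \qquad v,v'\in L_z^{\oplus b}.
\]
It is scalar-valued, because the numerator and the denominator both lie in the fibre of \(K_M+nL\).

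\begin{lemma}\label{lem:residue}
For fixed \(F,F'\in V^b\), almost surely
\[
        \sum_{z\in Z}\|q_z\|\,|F(z)|\,|F'(z)|<\infty
        \qquad\text{and}\qquad
        \sum_{z\in Z}q_z(F(z),F'(z))=0 .
\]
\end{lemma}

\begin{proof}
Given \(\omega\), the sections \(a\) are independent of \(s\), and their values have uniformly bounded moments. The first assertion thus follows from \eqref{eq:KR}.

Put \(f=\zeta\,F^t\Phi(a)F'\), and consider the Bochner--Martinelli form
\[
        \beta=f\wedge\frac{\sum_i(-1)^{i-1}\bar s_i\,d\bar s_1\wedge\dots\wedge\widehat{d\bar s_i}\wedge\dots\wedge d\bar s_n}{|s|^{2n}} .
\]
It does not depend on the local holomorphic trivialization of \(L\). As a current, \(d\beta\) is a nonzero dimensional constant times \(\sum_zq_z(F(z),F'(z))\,\delta_z\); see \cite[Chapter~5, \S1]{GH}. Moreover,
\[
        |\beta|\leq C\,|F|\,|F'|\,|a|^{n-1}\,|\nabla s|^{n-1}\,|s|^{1-2n}.
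\]
The variable \(|s(x)|^{-1}\) has uniformly bounded moments of each order less than \(2n\). H\"older's inequality gives \(\E\int_X|\beta|\leq C\|F\|\|F'\|\), so \(\beta\) is almost surely integrable. As \(X\) is complete, there are compactly supported cutoffs \(0\leq\chi_j\leq1\) with \(\chi_j\to1\) and \(\sup|d\chi_j|\to0\). Testing \(d\beta\) against them proves the second assertion.
\end{proof}

\subsection{Isotropy and dimension}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Let \(\cE_z=L_z^{\oplus b}/\ker\Phi(a(z))\), a space of dimension at most \(\rho\). For \eqref{eq:one}, give it the quotient norm.

For \eqref{eq:two}, note that almost surely \(\zeta\) has no zero on \(Z\), so \(q_z\) is nondegenerate on \(\cE_z\). In a suitable orthonormal basis, \(q_z(v,v')=\sum\lambda_iv_iv_i'\) with \(\lambda_i\geq0\). Give \(\cE_z\) the norm with square \(\sum\lambda_i|v_i|^2\), which is independent of this basis. Then \(q_z(v,v')=\langle v,C_zv'\rangle\) for an antiunitary map \(C_z\).

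In both cases put \(\cE=\bigoplus_{z\in Z}\cE_z\). By enumerating the zeros in each translate of \(\mathcal F\), we regard \(\cE\) as an invariant random subspace. By \eqref{eq:density}, \(\dimG\cE\leq\rho L^n\).

Choose a countable, dense, invariant subset \(\mathcal D\subset V^b\). By \eqref{eq:KR} and Lemma~\ref{lem:residue}, almost surely every \(F\in\mathcal D\) defines a vector \(F|_Z\in\cE\). Let \(W\) be the closed span of these vectors. Let \(G\subset V^b\oplus\cE\) be the closed span of the pairs \((F,F|_Z)\). Point evaluations are continuous, so every element of \(G\) is again of the form \((F,F|_Z)\). Hence \(G\to V^b\) is injective with dense image, and the kernel of \(G\to W\) embeds in \(\cK(V,Q)\). By \eqref{eq:rank},
\[
        b\dimG V=\dimG G\leq\dimG\cK(V,Q)+\dimG W .
\]
This proves \eqref{eq:one}. In the symmetric case, Lemma~\ref{lem:residue} says that \(W\) is orthogonal to its image under \(\bigoplus C_z\), which has the same dimension. Thus \(2\dimG W\leq\dimG\cE\), and \eqref{eq:two} follows.
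\end{proof}

\section{Recentering and the twisted kernel}\label{sec:recentering}

We keep the notation of Section~\ref{sec:volume}. A space of holomorphic sections is \emph{\(T\)-degenerate} if there is no point at which it generates all jets of order at most \(T\).

\begin{theorem}\label{thm:defect}
Let \(\Phi\) be \((T,\varepsilon)\)-injective. There is an invariant random subspace \(U\subseteq V\), almost surely \(T\)-degenerate, such that
\begin{equation}\label{eq:defect}
        \kappa(V)\leq b\dimG U+2\varepsilon b\dimG V .
\end{equation}
If \(X\) is generically large, then \(U=0\).
\end{theorem}

\subsection{Choice of centers}

Fix \(x\in X\), with local coordinates and a local trivialization of the line bundle, and transport them to each \(\gamma x\) by the deck group. A measurable set \(Y\subseteq\Omega\) determines the random set of centers
\[
        \Sigma_\omega=\{\gamma\in\Gamma:\gamma^{-1}\omega\in Y\}.
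\]
Given \(U\), let \(U_k\subseteq U\) consist of the sections vanishing to order at least \(k\) at \(\gamma x\) for every \(\gamma\in\Sigma_\omega\).

\begin{lemma}\label{lem:sparse}
Suppose that \(U\) generates the \(T\)-jets at \(x\) with positive probability. For every \(\eta>0\), there is a set \(Y\) of measure \(\delta>0\) such that
\[
        \dimG U-\dimG U_{T+1}\geq\delta(N_T-\eta).
\]
\end{lemma}

\begin{proof}
Let \(J_\gamma:U_\omega\to P_T\) be the jet at \(\gamma x\). Cauchy's estimates show that \((J_\gamma)_{\gamma\in\Gamma}\) is a bounded operator into \(\ell^2(\Gamma)\otimes P_T\). Hence there are \(c>0\), a finite set \(S\subseteq\Gamma\) containing \(e\), and a set \(Y_0\) of positive measure on which
\[
        J_eJ_e^*\geq c,\qquad \sum_{\gamma\notin S}\|J_\gamma J_e^*\|_{\mathrm{HS}}^2\leq c^2\eta .
\]
Since the action is free, \(Y_0\) has a subset \(Y\) of measure \(\delta>0\) which is disjoint from \(\gamma Y\) for all \(\gamma\in S\setminus\{e\}\).

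Put \(J=(J_\gamma)_{\gamma\in\Sigma_\omega}\); its target has dimension \(\delta N_T\). Write \(JJ^*=G_0+G_1\), where \(G_0\) is the block diagonal part. Then \(G_0\geq c\) and \(\tau(G_1^2)\leq c^2\eta\delta\), where \(\tau\) is the trace defining \(\dimG\). The projection \(P\) onto \(\ker JJ^*\) satisfies \(G_0P=-G_1P\). Therefore
\[
        c^2\tau(P)\leq\tau(PG_1^2P)\leq c^2\eta\delta .
\]
Since \(\ker J=U_{T+1}\), the claim follows from \eqref{eq:rank}.
\end{proof}

\subsection{The recentered limit}

\begin{proposition}\label{prop:step}
Let \(\Phi\) be \((T,\varepsilon)\)-injective. If \(U\) generates the \(T\)-jets at some fixed point with positive probability, there is an invariant random subspace \(U'\subsetneq U\) with
\[
        \kappa(U)\leq\kappa(U')+2\varepsilon b\,(\dimG U-\dimG U').
\]
\end{proposition}

\begin{proof}
Choose \(\eta>0\) so that \((\varepsilon+\eta)N_T\leq2\varepsilon(N_T-\eta)\). Apply Lemma~\ref{lem:sparse}, and set \(U'=U_{T+1}\). For \(0\leq k\leq T\), let \(\Pi_k\) be the projection of \(V\) onto \(U_k\ominus U_{k+1}\), and let \(\Pi'\) be the projection onto \(U'\). For \(\gamma\in\Sigma_\omega\), define
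\[
        j_\gamma F=\sum_{k=0}^T\bigl(\text{the Taylor term of degree \(k\) of \(\Pi_kF\) at \(\gamma x\)}\bigr)\in P_T .
\]
The operator \((j_\gamma)_\gamma\) is bounded, and it is injective on \(U\ominus U'\). Let \(\delta'\) be the probability that \(\omega\in Y\) and \(j_e\) is not surjective. Then
\begin{equation}\label{eq:bad}
        \delta(N_T-\eta)\leq\dimG U-\dimG U'\leq\delta N_T-\delta',
\end{equation}
so \(\delta'\leq\eta\delta\).

Let \(Q'\) be admissible for \(U'\). With \(w=T+\frac12\) and \(0<t<1\), put
\[
        Q_t=\sum_{k=0}^Tt^{-k}\Pi_k+t^{-w}Q',\qquad
        D_t=\sum_{k=0}^Tt^{-k}\Pi_k+t^{-w}\Pi' .
\]
The operator \(Q_t\) is admissible for \(U\), and \(D_t\) is an automorphism of \(U\). They have two limits as \(t\to0\). Globally, \(t^wQ_t\to Q'\) and \(t^wD_t\to\Pi'\) in norm. After recentering at \(\gamma\in\Sigma_\omega\) and rescaling, Taylor's formula gives
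\[
        (Q_tF)(\gamma x+tz)\to(j_\gamma F)(z),\qquad (D_tF)(\gamma x+tz)\to(j_\gamma F)(z).
\]
The errors are \(O(t^{1/2}\|F\|)\), uniformly for \(z\) in compact subsets of \(\C^n\).

Let \((s^t,a^t)\) and \((s',a')\) be the Gaussian sections of \(Q_t\) and \(Q'\). By Section~\ref{subsec:gauss}, along a sequence \(t\to0\) we have, almost surely and locally uniformly,
\[
        t^w(s^t,a^t)\to(s',a'),\qquad (s^t,a^t)(\gamma x+tz)\to(s^\gamma,a^\gamma)(z).
\]
Given \(\omega\), the components of \((s^\gamma,a^\gamma)\) are independent Gaussian polynomials with covariance \(j_\gamma j_\gamma^*\). If \(j_\gamma\) is surjective, they are almost surely general.

Let \(F\) be a weak limit of bounded vectors \(F_t\in D_t^{-1}\cK(U,Q_t)\). Transverse zeros persist in both limits, and \(\Phi\) is homogeneous. It follows that \(\Pi'F\in\cK(U',Q')\), and that
\[
        \Phi(a^\gamma(z))\,(j_\gamma F)(z)=0
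\]
at every transverse zero \(z\) of \(s^\gamma\), for every \(\gamma\in\Sigma_\omega\). The last condition confines \(j_\gamma F\) to a space of dimension at most \(\varepsilon bN_T\) if \(j_\gamma\) is surjective, and at most \(bN_T\) in any case.

The map \(F\mapsto(\Pi'F,(j_\gamma F)_\gamma)\) is injective on \(U^b\). Lemma~\ref{lem:usc} and \eqref{eq:rank} therefore give
\[
        \kappa(U)\leq\dimG\cK(U',Q')+(\varepsilon\delta+\delta')\,bN_T .
\]
Take the infimum over \(Q'\), and use \eqref{eq:bad} and the choice of \(\eta\).
\end{proof}

\subsection{Degenerate spaces of sections}

For a nonzero germ \(F\) at \(x\), let \(\nu_x(F)\in\mathbb N^n\) be the lexicographically least exponent in its Taylor term of lowest degree. Then \(\nu_x(FG)=\nu_x(F)+\nu_x(G)\), and germs with distinct values of \(\nu_x\) are linearly independent. We order exponents first by degree and then lexicographically.

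\begin{lemma}\label{lem:pde}
Let \(U\) be a \(T\)-degenerate space of holomorphic sections on \(X\). For almost every \(x\), the following holds in any coordinates centered at \(x\). If \(h_0,\dots,h_{m-1}\) are germs with \(\nu_x(h_i)=(iT,\dots,iT)\), then the map
\[
        (F_i)\longmapsto\sum_ih_iF_i
\]
is injective on \(U^m\).
\end{lemma}

\begin{proof}
Outside a proper analytic subset, the \(T\)-jets of \(U\) form a proper holomorphic subbundle of the jet bundle. Locally there, \(U\) is annihilated by a nonzero holomorphic differential operator of order at most \(T\). For almost every \(x\), its principal part \(P(\partial)\) at \(x\) is nonzero. This constant coefficient operator annihilates the lowest Taylor term \(F_0\) of every \(F\in U\setminus\{0\}\).

Let \(\partial^\beta\) be the lexicographically greatest monomial of \(P\), and let \(\alpha=\nu_x(F)\). If \(\alpha_l\geq\beta_l\) for all \(l\), then \(z^{\alpha-\beta}\) has nonzero coefficient in \(P(\partial)F_0\), which is impossible. Hence some coordinate of \(\nu_x(F)\) is less than \(T\). For \(F_i\neq0\), the least coordinate of \(\nu_x(h_iF_i)\) thus lies in \([iT,(i+1)T)\). So these exponents are distinct.
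\end{proof}

\begin{lemma}\label{lem:jets}
There is a line bundle \(H\) on \(M\) such that \(H^0_{(2)}(X,H)\) generates jets of every order at each point \(x\) lying on no compact irreducible analytic subset of positive dimension.
\end{lemma}

\begin{proof}
Let \(A\) be an ample line bundle whose curvature is the K\"ahler form. We use the standard \(L^2\)-estimate \cite{Demailly}: on a complete K\"ahler manifold, with values in a line bundle whose curvature dominates the K\"ahler form, every \(\bar\partial\)-closed \(L^2\)-form \(g\) of type \((n,1)\) equals \(\bar\partial u\) with \(\|u\|\leq\|g\|\). The usual argument with a cut-off logarithmic weight shows that \(H_0=K_M+kA\) is free on \(X\) for large \(k\). Its Bergman function \(B_0\) is invariant, hence bounded above and below by positive constants. Put \(H=K_M+H_0+A\).

Let \(B_m\) be the Bergman function of the \(L^2\)-sections of \(H_0\) vanishing to order at least \(m\) at \(x\). These form a subspace of finite codimension. Every \(L^2\)-holomorphic section tends to zero at infinity, and therefore so does \(B_0-B_m\). The analytic set \(\{B_m=0\}\) is thus compact, and \(x\) is isolated in it.

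Let \(f\) be a holomorphic section of \(H\) near \(x\). Let \(\chi\) be a cutoff, equal to one near \(x\), whose support contains no other zero of \(B_m\). For \(t>0\), dividing the metric of \(H_0\) by \(B_m+tB_0\) gives a smooth semipositive metric. Solve \(\bar\partial u=\bar\partial(\chi f)\) with this metric, and take a weak limit as \(t\to0\). We obtain a solution with \(\int_X|u|^2/B_m<\infty\). Since \(B_m\) is bounded, \(u\) is in \(L^2\). Since \(B_m=O(|z|^{2m})\), it vanishes at \(x\) to order greater than \(m-n\). The holomorphic section \(\chi f-u\) therefore has the same \((m-n)\)-jet as \(f\).
\end{proof}

\begin{proposition}\label{prop:nondegenerate}
If \(X\) is generically large, every invariant random subspace \(U\subseteq V\) which is almost surely \(T\)-degenerate is zero.
\end{proposition}

\begin{proof}
By Fubini's theorem, there is a point \(x\) at which Lemma~\ref{lem:jets} applies and at which Lemma~\ref{lem:pde} applies to almost every \(U_\omega\). Fix \(m\), and put \(T'=nmT\). Apply Lemma~\ref{lem:sparse} to the \(T'\)-jets of \(W=H^0_{(2)}(X,H)\), with \(\eta=\frac12\).

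For \(|\alpha|\leq T'\), let \(W_\alpha\) consist of the sections with \(\nu_{\gamma x}\geq\alpha\) for every \(\gamma\in\Sigma_\omega\). Let \(Y_\alpha\subseteq Y\) be the event that \(W_\alpha\) contains a section with \(\nu_x=\alpha\). Taking the coefficients of \(z^\alpha\) at the centers shows that the next step of this filtration has codimension at most \(\Prob(Y_\alpha)\) in \(W_\alpha\). Hence
\[
        \sum_{|\alpha|\leq T'}\Prob(Y_\alpha)\geq\delta\bigl(N_{T'}-\tfrac12\bigr),
\]
and the intersection \(Y_*\) of the \(Y_\alpha\) has measure at least \(\delta/2\).

For \(0\leq i<m\), let \(h_i\) be the Gaussian section of the projection onto \(W_{(iT,\dots,iT)}\). On \(Y_*\), almost surely \(\nu_x(h_i)=(iT,\dots,iT)\). There the map \((F_i)\mapsto\sum h_iF_i\) is injective on \(U^m\), by Lemma~\ref{lem:pde}. By ergodicity, almost every \(\omega\) has a translate in \(Y_*\), so the map is almost surely injective.

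Consider its closed graph
\[
        G=\Bigl\{\bigl((F_i),f\bigr)\in U^m\oplus H^0_{(2)}(X,L+H):f=\sum h_iF_i\Bigr\}.
\]
Both projections of \(G\) are injective. The \(h_i\) have bounded pointwise variance, so, given \(\omega\) and \(F\in U_\omega\), the product \(h_iF\) is almost surely in \(L^2\). Thus the first projection has dense image. By \eqref{eq:rank},
\[
        m\dimG U=\dimG G\leq h^0_{(2)}(X,L+H).
\]
The right-hand side is finite and independent of \(m\), so \(U=0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
Consider the invariant random subspaces \(U\subseteq V\), modulo null sets, which satisfy
\[
        \kappa(V)\leq\kappa(U)+2\varepsilon b\,(\dimG V-\dimG U).
\]
The space \(V\) is one of them. If \(U'\subseteq U\), an admissible operator for \(U'\) is admissible for \(U\), and so
\[
        \kappa(U)\leq\kappa(U')+b\,(\dimG U-\dimG U').
\]
The family is therefore closed under intersections of decreasing sequences. Since the dimension is finite and faithful, the infimum of any chain is such an intersection. By Zorn's lemma, the family has a minimal element \(U\).

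By Proposition~\ref{prop:step}, almost surely \(U\) fails to generate the \(T\)-jets at every point of a countable dense set. Generation of jets is an open condition, so \(U\) is almost surely \(T\)-degenerate. As \(\kappa(U)\leq b\dimG U\), we obtain \eqref{eq:defect}. The last assertion is Proposition~\ref{prop:nondegenerate}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We may assume \(h^0_{(2)}(X,B)>0\), and pass to the free line bundle \(L\) of Lemma~\ref{lem:free}. Take the twist of Theorem~\ref{thm:twists}(i). Then \eqref{eq:one} and Theorem~\ref{thm:defect} give
\[
        (1-2\varepsilon)\,h^0_{(2)}(X,B)\leq L^n/n!\leq\vol(B)/n! .
\]
Let \(\varepsilon\to0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let \(X\) be a generically large covering with \(h^0_{(2)}(X,K_M)>0\). Apply Lemma~\ref{lem:free} to \(K_M\). The divisor \(K_{M'}-L=K_{M'/M}+D\) is effective. With the twist of Theorem~\ref{thm:twists}(ii), inequality \eqref{eq:two} and Theorem~\ref{thm:defect} give
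\[
        (1-2\varepsilon)\,h^0_{(2)}(X,K_M)\leq\Bigl(\frac1{12}+\frac\varepsilon2\Bigr)\vol(K_M).
\]
Letting \(\varepsilon\to0\) proves the second assertion.

Now let \(X\) be the universal cover. Atiyah's index theorem \cite{Atiyah} gives
\[
        \chi(M,K_M)=h^{3,0}_{(2)}-h^{3,1}_{(2)}+h^{3,2}_{(2)}-h^{3,3}_{(2)},
\]
and the Hodge star gives \(h^{3,2}_{(2)}=h^{1,0}_{(2)}\). If the universal cover of a compact K\"ahler manifold has a nonzero \(L^2\)-harmonic one-form, it admits a proper holomorphic map onto the disc \cite{Gromov89,ABR}. The fibres of such a map would cover \(X\) by compact surfaces. Hence \(h^{1,0}_{(2)}=0\), and \(\chi(M,K_M)\leq h^0_{(2)}(X,K_M)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Write \(v=K_{M_0}^3\). We may assume \(p_g>0\). Choose a resolution \(\mu:M\to M_0\), with simple normal crossing exceptional divisor, on which the moving part \(L\) of \(|K_M|\) is free. Then \(L^3\leq v\).

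Fix \(\eta>0\) and a \((T,\eta)\)-injective twist as in Theorem~\ref{thm:twists}(ii). The integer \(T\) depends only on \(\eta\). Apply Theorems~\ref{thm:volume} and~\ref{thm:defect} to the trivial covering. We obtain a \(T\)-degenerate subspace \(U\subseteq H^0(M,L)\) with
\begin{equation}\label{eq:compact}
        (1-2\eta)\,p_g\leq\Bigl(\frac1{12}+\frac\eta2\Bigr)v+\dim U .
\end{equation}

Fix an integer \(m\geq1\), and put \(\alpha=3mT+4\). We use the following theorem of Ein--K\"uchle--Lazarsfeld \cite{EKL}: a nef and big divisor \(D\) on a projective variety has Seshadri constant at least \(\alpha\) at a very general point, provided that \(D^d\cdot Y\geq(d\alpha)^d\) for all subvarieties \(Y\) of dimension \(d\geq1\) through a very general point. If \(C(\varepsilon)\geq(3\alpha)^3\), this applies to \(K_{M_0}\), after passing to a Cartier multiple.

Let \(\sigma\) be the blow-up of a very general point \(x\in M\), with exceptional divisor \(E\). Then \(\sigma^*\mu^*K_{M_0}-(3mT+3)E\) is nef and big. By Kawamata--Viehweg vanishing, \(K_M+\lceil\mu^*K_{M_0}\rceil\) generates the \(3mT\)-jets at \(x\). Since \(\lceil\mu^*K_{M_0}\rceil\leq K_M\), so does \(2K_M\).

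Lemma~\ref{lem:pde} now gives \(m\dim U\leq h^0(M,3K_M)\). The image of the map defined by \(|3K_M|\) is a nondegenerate threefold of degree at most \(27v\). Therefore \(h^0(M,3K_M)\leq27v+3\leq30v\). Substituting in \eqref{eq:compact}, we find
\[
        (1-2\eta)\,p_g\leq\Bigl(\frac1{12}+\frac\eta2+\frac{30}m\Bigr)v .
\]
It remains to take \(\eta\) small and \(m\) large in terms of \(\varepsilon\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
By Stokes' theorem, the universal cover has no compact analytic subset of positive dimension. In particular, \(M\) has no rational curves, so \(K_M\) is nef by the cone theorem, and \(\vol(K_M)=K_M^3\). Riemann--Roch gives \(\chi(M,K_M)=K_M\cdot c_2(M)/24\). The claim follows from Theorem~\ref{thm:A}.
\end{proof}

\end{document}
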